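\documentclass[a4paper,UKenglish,cleveref,autoref,thm-restate]{lipics-v2021}
\usepackage{tikz}

\title{Termination of Integer Linear-Constraint Loops Is Undecidable}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Logic and verification}
\keywords{Linear-constraint loops, termination, undecidability}
\hideLIPIcs
\nolinenumbers

\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\code}{\operatorname{code}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\opinc}{\mathsf{inc}}
\newcommand{\opdec}{\mathsf{dec}}
\newcommand{\opzero}{\mathsf{zero}}
\newcommand{\opskip}{\mathsf{skip}}

\begin{document}

\maketitle

\begin{abstract}
The transitions of an integer linear-constraint loop are the integer points of a rational polyhedron. Whether termination of such loops is decidable has been open for twenty years. Carelli recently gave a polynomial-time algorithm for one variable, assuming a conjecture on generalized Collatz sequences. We settle the general problem, without any hypothesis: termination is undecidable, already for eleven variables. We also determine its exact degree. Termination is $\Pi^0_2$-complete, and it is so for every fixed number of variables from fifteen on. The upper bound follows from a proof that every non-terminating loop has an infinite trace of at most exponential growth. Finally, we show that the existence of a cycle is undecidable for ten variables, and that shortest cycles can be arbitrarily long for two variables, which answers a question of Carelli.
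\end{abstract}

\section{Introduction}

Termination provers often cut a program into simple loops and analyze each of them with linear arithmetic, for instance by searching for a ranking function~\cite{PR04}. The standard model of such a loop is the \emph{Single-Path Linear-Constraint Loop} (SLC). It may move from a state $\boldsymbol{x}\in\ZZ^n$ to any state $\boldsymbol{x}'\in\ZZ^n$ with
\begin{equation}\label{SLC}
A\begin{pmatrix}\boldsymbol{x}\\ \boldsymbol{x}'\end{pmatrix}\le b,
\end{equation}
where $A$ and $b$ have rational entries. The loop \emph{terminates} if no initial state admits an infinite computation. The question whether this property is decidable goes back to Braverman~\cite{Bra06}. It is studied in~\cite{BGM12}, surveyed in~\cite{BGOW25}, and left open by the most recent work on the subject~\cite{Car26,KOW26}.

Several neighboring problems are decidable. For loops with a deterministic affine update, there are decision procedures over $\RR$~\cite{Tiw04}, over $\QQ$~\cite{Bra06} and over $\ZZ$~\cite{HOW19}. For general SLCs with \emph{real} variables, Guilmant, Lefaucheux, Ouaknine and Worrell~\cite{GLOW24} solved the case of two variables, and Karimov, Ouaknine and Worrell~\cite{KOW26} have just proved decidability in all dimensions.

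The known undecidability results all go beyond the format~\eqref{SLC}. Termination over $\ZZ$ is undecidable for piecewise affine updates~\cite{BGM12,BA13}, and for SLCs in which an irrational coefficient is allowed~\cite{BGM12}. With rational coefficients, Ben-Amram, Genaim and Masud~\cite{BGM12} simulated Petri nets, that is, counter programs without zero tests.

The closest work on the integer problem itself is due to Carelli~\cite{Car26}. Its main theorem says that termination of one-variable SLCs is decidable in polynomial time, provided that the \emph{Reachability Conjecture} on the orbits of the maps $x\mapsto\lfloor (mx-a)/d\rfloor$ holds. The same paper shows that a one-variable SLC with a cycle has a cycle of length at most two, and asks whether a similar bound exists for every number of variables.

We show that the decidability statement does not extend to all dimensions, whether or not the conjecture holds. Our main result, Theorem~\ref{main}, is that termination over $\ZZ$ is \emph{undecidable for eleven variables} and \emph{$\Pi^0_2$-complete for fifteen or more}. So integer SLCs are exactly as hard as the question whether a Turing machine halts on all inputs. In particular, no effectively checkable kind of finite certificate can be complete for termination, or for non-termination. We do not prove the Reachability Conjecture, and the one-variable theorem remains conditional.

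A reduction from counter machines faces two obstacles. First, a convex relation cannot directly require an unbounded counter to be zero on one branch only. We get around this with three \emph{timers} that move along parabolas. At every moment one of them is braking as hard as it can, so that any deviation from the intended schedule makes it negative later. Second, the loop may start anywhere, while the timers work only from an exact initial state. We add a \emph{budget} that is spent in every other state, so that each infinite computation has to visit the right one.

Some ingredients have precedents. Monniaux~\cite{Mon19,Mon26} places states on a parabola to make them vertices of their convex hull, and detects a point below a parabola by running it down to the vertex and checking a sign. His results concern invariants of branching programs with a given initial state, but Lemmas~\ref{control} and~\ref{braking} use the same two devices. Testing a counter for zero by draining its complement is a classical Petri net technique~\cite{Lip76}. Our upper bound separates the constraints that can be given a rapidly growing slack from the others, as is done over $\RR$ in~\cite{KOW26}. The additional task here is to stay within the integers.

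The paper is organized as follows.

\textbf{Section~\ref{preliminaries}} fixes the terminology and recalls the classical results that we use.

\textbf{Section~\ref{simulation}} translates a two-counter program into an SLC whose infinite traces are, from some point on, faithful simulations of the program.

\textbf{Section~\ref{cycles}} treats cycles. Their length admits no uniform bound for two variables, and their existence is undecidable for ten.

\textbf{Section~\ref{termination}} proves the main theorem from three lemmas: two reductions and a bound on the growth of traces.

\textbf{Section~\ref{proofs}} contains the complete proofs of the lemmas that are only sketched earlier.

\textbf{Section~\ref{conclusion}} lists what remains open.

\section{Preliminaries}\label{preliminaries}

\subsection{Notation}

The set $\NN$ contains $0$. We write $\conv(S)$ for the convex hull of $S$ and $\|\cdot\|$ for the maximum norm. Inequalities between vectors are read entrywise. As usual, $\Sigma^0_1$ is the class of recursively enumerable sets, and $\Pi^0_2$ is the class of sets defined by a formula $\forall a\,\exists b\,\varphi$ with $\varphi$ decidable. Hardness refers to many-one reductions.

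\subsection{Loops}

An SLC over $n$ variables is a polyhedron $\cR\subseteq\RR^{2n}$ given by a system~\eqref{SLC}. After scaling, $A$ and $b$ have integer entries. A \emph{state} is a vector in $\ZZ^n$, and a \emph{transition} is a pair of states that lies in $\cR$. A \emph{trace} is a sequence of states in which consecutive states form transitions. A trace $s_0,\dots,s_k$ with $k\ge1$ and $s_k=s_0$ is a \emph{cycle} of length $k$. An SLC \emph{terminates} if it has no infinite trace.

We also use constraints saying that a linear image of $(\boldsymbol{x},\boldsymbol{x}')$ lies in the convex hull of finitely many integer points. These can be effectively rewritten in the form~\eqref{SLC}~\cite{Sch86}. Adding a variable that is constrained to be $0$ affects neither termination nor cycles. Hence a lower bound for $n$ variables also holds for more variables.

\subsection{Counter programs}

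A \emph{counter program} $P$ works on two counters $x_1,x_2\in\NN$. It consists of finitely many instructions. Each has at most two successors, chosen nondeterministically, and one of the operations
\[\opinc_j,\quad \opdec_j,\quad \opzero_j,\quad \opskip \qquad (j\in\{1,2\}).\]
The operation $\opinc_j$ adds one to $x_j$. The operation $\opdec_j$ subtracts one and can be executed only if $x_j>0$. The operation $\opzero_j$ can be executed only if $x_j=0$. Neither $\opzero_j$ nor $\opskip$ changes the counters.

There is a \emph{first} instruction, and a \emph{last} instruction without successors. A \emph{round} is a computation that begins at the first instruction with counters $(0,0)$ and ends by executing the last one. We only consider programs whose rounds end with counters $(0,0)$. To ensure this, we let a program finish by \emph{clearing}: it decrements the counters any number of times and then executes $\opzero_1$ and $\opzero_2$.

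The usual deterministic two-counter machines are easily written as counter programs, since a conditional decrement is a choice between $\opzero_j$ and $\opdec_j$. Their halting problem on counters $(0,0)$ is $\Sigma^0_1$-complete~\cite[Chapter~14]{Min67}. Thus the existence of a round is $\Sigma^0_1$-hard. It is $\Pi^0_2$-complete to decide whether a Turing machine halts on all inputs~\cite{Rog67}, and we use this in the following form.

\begin{proposition}\label{minsky}
From a Turing machine $T$ one can compute a deterministic two-counter machine $U$ with the following properties.
\begin{enumerate}
\item $T$ halts on all inputs if and only if $U$ halts from $(m,0)$ for all $m\in\NN$.
\item If $U$ does not halt from $(m,0)$, then the counters are unbounded in that computation.
\end{enumerate}
\end{proposition}

\begin{proof}
Turn $T$ into a register machine that first empties all registers except the input register, and then counts its steps in an additional register. Minsky's simulation~\cite[Chapter~14]{Min67} stores the registers as the exponents of the primes $2,3,5,\dots$ in the first counter. Let $U$ increment the first counter and then run this simulation. From $(m,0)$, it simulates $T$ on the exponent of $2$ in $m+1$. The step register gives the second property.
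\end{proof}

\subsection{Farkas' lemma}

The next statement is classical~\cite[Chapter~7]{Sch86}. Its proof by Fourier--Motzkin elimination is valid over every ordered field.

\begin{proposition}[Farkas' lemma]\label{farkas}
Let $F$ be an ordered field, $M\in F^{k\times n}$ and $a\in F^{1\times n}$. If $aw\le0$ for all $w\in F^n$ with $Mw\le0$, then $a=\nu^TM$ for some $\nu\in F^k$ with $\nu\ge0$.
\end{proposition}

\section{Simulation of Counter Programs}\label{simulation}

\subsection{Finite control}

It is convenient to work first with a control graph. A \emph{controlled system} over $d$ variables consists of
\begin{itemize}
\item a finite directed graph with edges $e_0,\dots,e_\ell$, in which every vertex has at most three outgoing edges, and these have consecutive indices;
\item a \emph{label} $\lambda(e)\in\ZZ^d$ for each edge $e$;
\item a matrix $D\in\ZZ^{d\times d}$ and a rational polyhedron $K\subseteq\RR^d$, called the \emph{guard}.
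\end{itemize}
A \emph{run} is a sequence of pairs $(e,u)$ with $u\in K\cap\ZZ^d$ such that, for consecutive pairs $(e,u)$ and $(e',u')$, the edge $e'$ starts where $e$ ends and $u'=Du+\lambda(e)$. Note that the matrix and the guard do not depend on the edge.

Put $\code(e_i):=\bigl(i,\binom i2\bigr)$ and
\[Q:=\conv\bigl\{(\code(e),\code(e'),\lambda(e))\mid e'\text{ starts where }e\text{ ends}\bigr\}.\]
The \emph{encoding} of the system is the SLC over the $d+2$ variables $(c,u)$, where $c=(c_1,c_2)$, given by
\[u\in K\quad\text{and}\quad(c,\;c',\;u'-Du)\in Q.\]
Replacing the edges of a run by their codes gives a trace of the encoding, and we identify the run with this trace. The encoding may have other traces, but none that starts at a code and is infinite.

\begin{lemma}\label{control}
Consider an infinite trace of the encoding.
\begin{enumerate}
\item Every state satisfies $c_1\ge0$, and $c_1=0$ implies $c=\code(e_0)$.
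\item If $c$ is the code of an edge in some state, then the suffix starting at that state is a run.
\end{enumerate}
\end{lemma}

\begin{proof}[Sketch of proof]
The codes are in strictly convex position, and three consecutive codes span a triangle without further integer points. See Section~\ref{proofs} for the details.
\end{proof}

\subsection{Timers}

A \emph{timer} is a pair of variables $(v,y)$, its \emph{velocity} and its \emph{height}, with guard $y\ge0$. An edge with label $(\alpha,\beta)$ updates it by
\[v'=v+\alpha,\qquad y'=y+2v+\beta.\]
\emph{All timer labels will satisfy $\alpha\le1$ and $\beta\le1$.} We call a timer \emph{doomed} if $v\le0$ and $y<v^2$.

\begin{lemma}\label{braking}
In an infinite run, no timer is ever doomed.
\end{lemma}

\begin{proof}
Suppose that $v=-k\le0$ at some moment. After $s$ further steps the velocity is at most $s-k$. Hence after $k$ steps the height is at most
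\[y+\sum_{s=0}^{k-1}\bigl(2(s-k)+1\bigr)=y-k^2.\]
The guard gives $y\ge k^2$.
\end{proof}

We use three timers $(v_i,y_i)$, with indices taken modulo $3$. Let $i\in\{1,2,3\}$, and let $p,q\in\{-1,0,1\}$ satisfy $pq=0$. A \emph{block of type} $(i;p,q)$ is a vertex with a self-loop and at most two other outgoing edges, its \emph{exits}. Their timer labels are given in Table~\ref{tab:block}. The table also defines, for each integer $N$, a valuation $H_i(N,p)$ of the three timers.

\begin{table}[ht]
\centering
\caption{A block of type $(i;p,q)$. Values are pairs $(v,y)$ and labels are pairs $(\alpha,\beta)$.}
\label{tab:block}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c|c}
Timer & Value in $H_i(N,p)$ & Label of the self-loop & Label of an exit\\\hline
$i$ (brakes) & $(-N,\ N^2)$ & $(1,\ 1)$ & $(0,\ 0)$\\
$i+1$ (turns) & $(N,\ (N+1-p)^2)$ & $(-2,\ 2(p+q-1))$ & $(-q,\ q^2-(1-p)^2)$\\
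$i+2$ (rises) & $(0,\ 0)$ & $(1,\ 1)$ & $(q,\ 1)$
\end{tabular}
\end{table}

Since $pq=0$, every entry of every label is at most $1$. Moreover, on each edge the three values of $\alpha$ add up to $0$. We therefore do not store $v_3$, and treat it as an abbreviation for $-v_1-v_2$.

\begin{lemma}\label{block}
Suppose that a block of type $(i;p,q)$ is entered with timer values $H_i(N,p)$, where $N\ge0$.
\begin{enumerate}
\item Taking the self-loop $N$ times and then an exit leads to the values $H_{i+1}(N+q,q)$. All heights along the way are nonnegative and $O((N+1)^2)$.
\item Taking an exit after fewer than $N$ self-loops makes a timer doomed. So does taking the self-loop $N+1$ times.
\end{enumerate}
\end{lemma}

\begin{proof}[Sketch of proof]
The motion is shown in Figure~\ref{fig:timers}. Timer $i$ needs the label $(1,1)$ for $N$ steps, which rules out an early exit. By then, timer $i+1$ is falling and has no height to spare, which rules out a late exit. The computation is in Section~\ref{proofs}.
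\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=3.2,yscale=1.4]
\draw[->] (0,0) -- (3.15,0) node[right] {time};
\draw[->] (0,0) -- (0,1.7);
\node[left] at (0,1) {$N^2$};
\foreach \s/\ca/\cb/\cc in {0/blue/red/black,1/red/black/blue,2/black/blue/red}{
  \draw[\ca,ultra thick,domain=0:1] plot ({\s+\x},{(1-\x)*(1-\x)});
  \draw[\cb,domain=0:1] plot ({\s+\x},{1+2*\x*(1-\x)});
  \draw[\cc,domain=0:1] plot ({\s+\x},{\x*\x});
  \draw[dotted] ({\s+1},0) -- ({\s+1},1.6);
}
\node[below] at (0.5,0) {block 1};
\node[below] at (1.5,0) {block 2};
\node[below] at (2.5,0) {block 3};
\end{tikzpicture}
\caption{The heights $y_1$ (blue), $y_2$ (red) and $y_3$ (black) for large $N$. Braking is drawn thick.}
\label{fig:timers}
\end{figure}

\subsection{Instructions}

Given a counter program $P$, we define a controlled system $\cS(P)$ over the seven variables $v_1,v_2,y_1,y_2,y_3,x_1,x_2$. The guard is $y_1,y_2,y_3,x_1,x_2\ge0$. The matrix $D$ maps $y_i$ to $y_i+2v_i$ and fixes the other variables. Label entries that we do not mention are $0$.

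For an instruction, put $\delta=1$ if it is an increment, $\delta=-1$ if it is a decrement, and $\delta=0$ otherwise. We represent it by three blocks, numbered 1, 2, 3, of types
\[(1;0,0),\qquad(2;0,\delta),\qquad(3;\delta,0).\]
Block 1 has an exit to block 2, and block 2 has an exit to block 3. Block 3 has an exit to block 1 of each successor instruction. The counters are updated as follows.
\begin{itemize}
\item For $\opinc_j$ and $\opdec_j$, the exit of block 2 adds $\delta$ to $x_j$.
\item For $\opzero_j$, the self-loop of block 1 subtracts $1$ from the \emph{other} counter $x_{3-j}$, and the self-loop of block 2 adds $1$ to it.
\end{itemize}
There are two more vertices, \emph{idle} and \emph{end}. The vertex idle has a self-loop $e_0$ with label $0$. It also has the \emph{start edge} $e_1$, which adds $1$ to $y_2$ and leads to block 1 of the first instruction. Block 3 of the last instruction has an exit to end. From there, the \emph{stop edge} subtracts $1$ from $y_2$ and leads to idle. We number the edges so that those leaving the same vertex are consecutive.

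The \emph{simulation} of a round is the following path. It begins with the start edge and finishes with the stop edge. In between, each instruction that is executed with $x_1+x_2=N$ contributes its three blocks, whose self-loops are taken $N$, $N$ and $N+\delta$ times.

\begin{lemma}\label{rounds}
Suppose that $\cS(P)$ takes the start edge with all variables equal to $0$.
\begin{enumerate}
\item The simulation of any round respects the guard and ends with all variables equal to $0$.
\item If an infinite run continues from here and returns to idle, then its path up to the first return is the simulation of a round.
\end{enumerate}
\end{lemma}

\begin{proof}[Sketch of proof]
Between instructions, the timers have the values $H_1(N,0)$ with $N=x_1+x_2$. So block 1 of $\opzero_j$ subtracts exactly $x_1+x_2$ from $x_{3-j}$, which is possible only if $x_j=0$. The induction is carried out in Section~\ref{proofs}.
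\end{proof}

\subsection{Forcing the initial state}

Let $\cR_9(P)$ be the encoding of $\cS(P)$. It has nine variables. We call a state a \emph{ground state} if these nine variables are all $0$, so that in particular $c=\code(e_0)$. A transition between two ground states is a \emph{rest}. Put
\[W:=c_1+y_1+y_2+y_3+x_1+x_2,\qquad\kappa:=2(W+W')-1,\]
where $W'$ is the same sum in the next state. The \emph{cost} $\kappa$ of a transition is an affine function of its two states, and a rest has cost $-1$. We obtain $\cR_{10}(P)$ from $\cR_9(P)$ by adding a variable $z$ with
\[z\ge0,\qquad z'=z-\kappa.\]
We obtain $\cR_{11}(P)$ by adding a further variable $\bar z$ with
\[\bar z\ge0,\qquad\bar z'=\bar z+2\kappa+1.\]

\begin{proposition}\label{structure}
Every infinite trace of $\cR_{10}(P)$ has a suffix that starts in a ground state and follows a concatenation of copies of $e_0$ and simulations of rounds. For an infinite trace of $\cR_{11}(P)$, this concatenation contains infinitely many rounds.
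\end{proposition}

\begin{proof}
By the guard and Lemma~\ref{control}, all summands of $W$ are nonnegative integers. A transition with $W+W'\ge1$ decreases $z$ by at least $1$. Hence infinitely many transitions have $W=W'=0$. In such a transition $c=c'=\code(e_0)$ by Lemma~\ref{control}, so $y_i'=y_i+2v_i$ and $v_i'=v_i$. As $y_i=y_i'=0$, all velocities vanish, and the transition is a rest.

From the first rest on, the first nine variables form a run of $\cS(P)$, again by Lemma~\ref{control}. This run returns to idle infinitely often, so repeated use of Lemma~\ref{rounds} gives the first claim. If there are only finitely many rounds, then almost all transitions are rests. Each rest decreases $\bar z$ by $1$, so this cannot happen in $\cR_{11}(P)$.
\end{proof}

For the converse, let $\rho$ be a round. By Lemma~\ref{rounds}, there is a trace of $\cR_9(P)$ that leaves the ground state, follows the simulation of $\rho$, and returns to the ground state. Each of its transitions involves a state with $c_1\ge1$, and thus has cost at least $1$. Let $C(\rho)$ be their total cost. The \emph{stage} of $\rho$ consists of $C(\rho)$ rests followed by this trace. The definitions give the following.

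\begin{observation}\label{stage}
The stage of $\rho$ has at most $2C(\rho)$ transitions. Along it, $z$ first rises by $C(\rho)$ and then falls by $C(\rho)$, while $\bar z$ first falls by $C(\rho)$ and then rises by at least $2C(\rho)$.
\end{observation}

\section{Cycles}\label{cycles}

Carelli~\cite[Section~3]{Car26} asks whether for each $n$ there is a number $M(n)$ such that every $n$-variable SLC with a cycle has a cycle of length at most $M(n)$, and proves that $M(1)=2$ works. It turns out that $n=1$ is the only such case.

\begin{proposition}\label{twovar}
For every $k\ge1$ there is a two-variable SLC whose shortest cycle has length $k$.
\end{proposition}

\begin{proof}
Take the constraints $0\le y\le1$ and $x'=x+1-ky$. Summing the equation along a cycle shows that $k$ divides its length. The states $(0,0),(1,0),\dots,(k-2,0),(k-1,1)$ form a cycle of length $k$.
\end{proof}

One might still hope for a bound that depends on the coefficients as well. With ten variables, no such bound is computable.

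\begin{theorem}\label{cycle}
For every fixed $n\ge10$, the existence of a cycle in an $n$-variable SLC is $\Sigma^0_1$-complete. Consequently, the length of a shortest cycle is not bounded by any computable function of the size of the SLC.
\end{theorem}

\begin{proof}
Membership in $\Sigma^0_1$ is clear. We claim that $\cR_{10}(P)$ has a cycle if and only if $P$ has a round. The stage of a round, started with $z=0$, is a cycle by Observation~\ref{stage}. Conversely, repeat a cycle forever. If $P$ has no round, then by Proposition~\ref{structure} almost all transitions are rests. Rests increase $z$, which contradicts periodicity.

The existence of a cycle of a given length is an integer linear program. A computable bound on the length would therefore make the problem decidable.
\end{proof}

\section{Termination}\label{termination}

We can now state our main result.

\begin{theorem}\label{main}
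The following statements hold for SLCs over the integers.
\begin{enumerate}
\item For every fixed $n\ge11$, termination of $n$-variable SLCs is undecidable.
\item Termination of SLCs is $\Pi^0_2$-complete, and it remains so for every fixed number $n\ge15$ of variables.
\end{enumerate}
\end{theorem}

The proof is split into Lemmas~\ref{eleven}, \ref{fifteen} and~\ref{growth}. The first of them needs nothing beyond Section~\ref{simulation}.

\begin{lemma}\label{eleven}
The SLC $\cR_{11}(P)$ has an infinite trace if and only if $P$ has a round.
\end{lemma}

\begin{proof}
An infinite trace yields a round by Proposition~\ref{structure}. Conversely, let $\rho$ be a round. Start in the ground state with $z=0$ and $\bar z=C(\rho)$, and repeat the stage of $\rho$ forever. By Observation~\ref{stage}, both $z$ and $\bar z$ stay nonnegative.
\end{proof}

To gain a quantifier, we have to rule out traces that repeat the same round.

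\begin{lemma}\label{fifteen}
From a machine $U$ as in Proposition~\ref{minsky} one can compute an SLC over $15$ variables that terminates if and only if $U$ halts from $(m,0)$ for all $m\in\NN$.
\end{lemma}

\begin{proof}[Sketch of proof]
Each round guesses an input $m$ and runs $U$ on it for a while. One new variable keeps the guesses bounded along a trace. Three more maintain an account that earns about $(x_1+x_2)^3/3$ per step, and pays a fee per step that grows with the number of completed rounds. The account stays nonnegative only if the counters are unbounded, and this requires an input on which $U$ does not halt. Conversely, such an input gives an infinite trace, because the cubic income outgrows the quadratic cost of the timers. Section~\ref{proofs} gives the construction and the estimates.
\end{proof}

A state may have infinitely many successors, so it is not obvious that termination belongs to the arithmetical hierarchy at all. The last lemma allows us to assume finite branching.

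\begin{lemma}\label{growth}
If an SLC has an infinite trace, then there are $C\in\NN$ and an infinite trace $s_0,s_1,\dots$ with $\|s_t\|\le C^{t+1}$ for all $t$.
\end{lemma}

\begin{proof}[Sketch of proof]
We view a trace as a vector of power series and apply Farkas' lemma over $\QQ(X)$. This splits the constraints into two groups. In the first, the slack grows at most exponentially along every trace. We can shrink the trace to exponential size without changing these slacks. The constraints of the second group are then repaired by adding an integer sequence of exponential growth. The full argument is in Section~\ref{proofs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first statement follows from Lemma~\ref{eleven}, since the existence of a round is undecidable. Proposition~\ref{minsky} and Lemma~\ref{fifteen} give $\Pi^0_2$-hardness for $15$ variables.

For the upper bound, fix $C$. The finite traces with $\|s_t\|\le C^{t+1}$ for all $t$ form a finitely branching tree. By Lemma~\ref{growth} and K\H{o}nig's lemma, an SLC terminates if and only if
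\[\forall C\ \exists k:\ \text{there is no trace }s_0,\dots,s_k\text{ with }\|s_t\|\le C^{t+1}\text{ for all }t\le k.\]
The condition after the quantifiers is decided by a finite search.
\end{proof}

\begin{remark}
There is no conflict with decidability over $\RR$~\cite{KOW26}. Integrality is essential both in Lemma~\ref{control} and in Proposition~\ref{structure}, where $W+W'<1$ implies $W=W'=0$.
\end{remark}

\section{Proofs}\label{proofs}

\subsection{Simulation of Counter Programs}

\begin{proof}[Proof of Lemma~\ref{control}]
Every state of an infinite trace begins a transition, so it satisfies $u\in K$. For such a transition, write $(c,c',u'-Du)$ as a convex combination of the points that define $Q$. Let $\theta_j$ be the total weight of the points whose first component is $\code(e_j)$. Then $c_1=\sum_j\theta_jj\ge0$, and $c_1=0$ forces $\theta_0=1$. This proves the first statement.

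Now suppose that $c=\code(e_i)$. From $\sum_j\theta_jj=i$ and $\sum_j\theta_j\binom j2=\binom i2$ we get
\[\sum_j\theta_j(j-i)^2=0,\]
so $\theta_i=1$. Hence $u'=Du+\lambda(e_i)$, and $c'$ lies in the convex hull of the codes of the edges that can follow $e_i$. For some $a$, these codes are among the three points $\bigl(j,\binom j2\bigr)$ with $a\le j\le a+2$. The triangle on these points has side vectors $(1,a)$ and $(1,a+1)$, whose determinant is $1$. Its only integer points are therefore its vertices. So $c'$ is the code of an edge that can follow $e_i$, and the second statement follows by induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{block}]
By induction on $s$, the values $(v,y)$ after $s$ self-loops are
\begin{align*}
\text{timer }i:&\quad\bigl(s-N,\ (N-s)^2\bigr),\\
\text{timer }i+1:&\quad\bigl(N-2s,\ (N+1-p)^2+2s(N-s+p+q)\bigr),\\
\text{timer }i+2:&\quad\bigl(s,\ s^2\bigr).
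\end{align*}
Note that $-1\le p+q\le1$, because $pq=0$.

\smallskip
\noindent\textbf{Statement 1.} Let $0\le s\le N$. All three heights are $O((N+1)^2)$, and only the second could be negative. It is nonnegative if $p+q\ge0$. If $p+q=-1$, then $p\le0$, and it is at least $(N+1)^2-2N>0$.

At $s=N$ the timers have the values
\[(0,\ 0),\qquad\bigl(-N,\ N^2+2(1+q)N+(1-p)^2\bigr),\qquad(N,\ N^2).\]
An exit turns them into
\[(0,\ 0),\qquad\bigl(-(N+q),\ (N+q)^2\bigr),\qquad\bigl(N+q,\ (N+1)^2\bigr).\]
These are the values of timers $i$, $i+1$, $i+2$ in $H_{i+1}(N+q,q)$.

\smallskip
\noindent\textbf{Statement 2.} Suppose that an exit is taken after $s<N$ self-loops, and put $k=N-s\ge1$. Timer $i$ moves from $(-k,k^2)$ to $(-k,k^2-2k)$, so it is doomed.

After $N+1$ self-loops, timer $i+1$ has velocity $-(N+2)$ and height
\[(N+1-p)^2+2(N+1)(p+q-1).\]
If $p\ge0$, this is at most $(N+1)^2$. If $p=-1$, then $q=0$ and it equals $(N+2)^2-4(N+1)$. In both cases it is less than $(N+2)^2$, so the timer is doomed.
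\end{proof}

\begin{proof}[Proof of Lemma~\ref{rounds}]
We maintain the following invariant. Whenever block 1 of an instruction is entered, $x_1$ and $x_2$ are the counters of a computation of $P$ that has reached this instruction, and the timers have the values $H_1(N,0)$ with $N=x_1+x_2$. In $H_1(0,0)$, we have $y_2=1$ and all other timer variables are $0$. So the start edge establishes the invariant.

Suppose that the invariant holds and that the self-loops of the three blocks are taken $N$, $N$ and $N+\delta$ times. By Lemma~\ref{block}, the timers pass through
\[H_1(N,0)\ \longrightarrow\ H_2(N,0)\ \longrightarrow\ H_3(N+\delta,\delta)\ \longrightarrow\ H_1(N+\delta,0)\]
with nonnegative heights, where the last step assumes $N+\delta\ge0$. The guard on the counters holds throughout if and only if the instruction is executable:
\begin{itemize}
\item For $\opinc_j$ and $\opskip$, both conditions always hold.
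\item For $\opdec_j$, the exit of block 2 replaces $x_j$ by $x_j-1$. The guard holds if and only if $x_j\ge1$, and then $N+\delta\ge0$.
\item For $\opzero_j$, block 1 lowers $x_{3-j}$ to $x_{3-j}-N=-x_j$, and block 2 restores it. The guard holds if and only if $x_j=0$.
\end{itemize}
In each case the net effect on the counters is that of the instruction, so the invariant is preserved. After the last instruction the counters are $(0,0)$ and the timers are $H_1(0,0)$. The stop edge then makes all variables $0$. This proves the first statement.

In an infinite run the guard holds and, by Lemma~\ref{braking}, no timer is doomed. Applying Lemma~\ref{block} to one block after another shows that the self-loops are taken exactly as often as assumed above. Thus the run follows a computation of $P$. It can return to idle only through the last instruction and the stop edge, which proves the second statement.
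\end{proof}

\subsection{Termination}

\begin{proof}[Proof of Lemma~\ref{fifteen}]
Let $P$ be the following counter program.
\begin{enumerate}
\item Execute $\opinc_2$ any number of times. We call this number the \emph{input} of the round.
\item Execute the pair $\opdec_2$, $\opinc_1$ any number of times, and then $\opzero_2$.
\item Run $U$ for any number of steps, stopping at the latest when it halts.
\item Execute $\opskip$ any number of times.
\item Clear the counters.
\end{enumerate}
Choices are implemented with additional $\opskip$ instructions, so that each repetition and each step of $U$ takes a bounded number of instructions. In a round with input $m$, part 3 starts with counters $(m,0)$.

We extend $\cS(P)$ by four variables $r,h,g,f$ with the updates
\[r'=r+\lambda_r,\qquad h'=h+\lambda_h,\qquad g'=g+h+\lambda_g,\qquad f'=f+g,\]
and we add to the guard the conditions
\[r\ge0,\qquad f\ge0,\qquad-(x_1+x_2)\le h\le x_1+x_2.\]
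The new label entries are $0$, with these exceptions.
\begin{itemize}
\item On the exit of block 1, we put $\lambda_r=-1$ for the instruction $\opinc_2$ of part 1, and $\lambda_r=1$ for the instruction $\opdec_2$ of part 2.
\item In every instruction, $\lambda_h=\delta$ on the self-loop of block 1 and $\lambda_h=-\delta$ on the self-loop of block 2. If $\delta=-1$, then also $\lambda_g=1$ on these two self-loops.
\item On the stop edge, $\lambda_g=-1$.
\end{itemize}
Let $\cR_{15}$ be the encoding of the extended system, together with $z$ and $\bar z$ as in $\cR_{11}(P)$. It has $15$ variables. Deleting $r,h,g,f$ maps its traces to traces of $\cR_{11}(P)$.

\smallskip
\noindent\textbf{Step 1: the new variables during a round.}
Consider the simulation of a round with input $m$ that starts with $h=0$ and $g=\gamma$. The variable $r$ falls by $m$ and then returns to its initial value.

Take an instruction that begins with $x_1+x_2=N$ and $h=0$. The variable $h$ moves to $\delta N$ in block 1 and back to $0$ in block 2. If $\delta\ne0$, the counters do not change before the exit of block 2, so the guard on $h$ holds. Summing $h$ over the transitions of the instruction gives
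\[\delta\bigl((0+\dots+(N-1))+N+(N+\dots+1)\bigr)=\delta N(N+1).\]
For $\delta=-1$, the labels $\lambda_g$ contribute another $2N$. Thus $g$ changes by $N(N+1)$, by $0$ or by $-N(N-1)$, according as $\delta$ is $1$, $0$ or $-1$. In all cases the change is $G(N+\delta)-G(N)$, where
\[G(N):=\frac{N^3-N}{3}.\]
By induction, $g=\gamma+G(x_1+x_2)$ between instructions. During an instruction that begins with counter sum $N$, we have
\begin{equation}\label{gbound}
|g-\gamma-G(N)|\le N(N+1),
\end{equation}
and $g$ is constant if $\delta=0$. Since $G(N)-N(N+1)=N(N+1)(N-4)/3\ge-4$, we have $g\ge\gamma-4$ throughout the round. After the stop edge, $h=0$ and $g=\gamma-1$. The edge $e_0$ leaves $r$, $h$ and $g$ unchanged when $h=0$.

\smallskip
\noindent\textbf{Step 2: if $U$ halts on all inputs, then $\cR_{15}$ terminates.}
Suppose that there is an infinite trace. By Proposition~\ref{structure}, it has a suffix that starts in a ground state and consists of copies of $e_0$ and infinitely many simulations of rounds. By Lemma~\ref{control}, the new variables follow their labels along this suffix. In its first state, the guard forces $h=0$. Let $r_0$ and $g_0$ be the values of $r$ and $g$ in that state.

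Every round of the suffix starts with $r=r_0$, so its input is at most $r_0$. As $U$ halts on these finitely many inputs, the counter sum is bounded in all these rounds. The $j$-th round starts with $g=g_0-j+1$, so~\eqref{gbound} shows that $g$ tends to $-\infty$ along the trace. Since $f'=f+g$, the guard $f\ge0$ eventually fails. This is a contradiction.

\smallskip
\noindent\textbf{Step 3: if $U$ does not halt from $(m,0)$, then $\cR_{15}$ has an infinite trace.}
The constants in the following estimates may depend on $U$ and $m$. The computation of $U$ from $(m,0)$ is deterministic and has unbounded counters, so it never repeats a configuration. For $j\ge1$ put $N_j:=m+j^2$. Let $\rho_j$ be the round with input $m$ that runs $U$ until the counter sum first equals $N_j$, and then makes $N_j^2$ repetitions in part 4.

There are $O(N_j^2)$ configurations of $U$ with counter sum at most $N_j$. Hence $\rho_j$ executes $O(N_j^2)$ instructions. By Lemma~\ref{block}, each takes $O(N_j)$ transitions, each of cost $O(N_j^2)$. On the other hand, each repetition in part 4 costs at least $\sum_{s\le N_j}s^2\ge N_j^3/3$, because of the braking timer. Therefore
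\[C(\rho_j)=\Theta(N_j^5)=\Theta(j^{10}).\]

Concatenate the stages of $\rho_1,\rho_2,\dots$, starting with $z=h=g=0$ and $r=m$. By Lemma~\ref{rounds}, Observation~\ref{stage} and Step 1, all constraints hold, except possibly $\bar z\ge0$ and $f\ge0$. The initial values of $\bar z$ and $f$ are still free, so it suffices to show that these two variables are bounded from below.

By Observation~\ref{stage}, throughout stage $j$ the variable $\bar z$ exceeds its initial value by at least
\[\sum_{i<j}C(\rho_i)-C(\rho_j).\]
This tends to $+\infty$, since the sum is $\Theta(j^{11})$.

In stage $j$ we have $\gamma=1-j$, so $g\ge-j-3$. The decreases of $f$ in this stage thus add up to at most $2C(\rho_j)(j+3)=O(j^{11})$. In part 4 there are at least $N_j^3$ transitions with $g=1-j+G(N_j)$. For large $j$, they increase $f$ by $\Omega(j^{12})$. So, for large $j$, stage $j$ has a net gain of $\Omega(j^{12})$, while $f$ never drops by more than $O(j^{11})$ within it. Hence $f$ is bounded from below as well.
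\end{proof}

\begin{proof}[Proof of Lemma~\ref{growth}]
Write the SLC as $A_0\boldsymbol{x}+A_1\boldsymbol{x}'\le b$, with $k$ rows and integer entries. Let $s_0,s_1,\dots$ be an infinite trace, and put
\[s:=\sum_{t\ge0}s_tX^t\in\ZZ[[X]]^n,\qquad M:=A_1+XA_0.\]
The coefficient of $X^{t+1}$ in $Ms$ is $A_0s_t+A_1s_{t+1}$. We write $M_i$ for the $i$-th row of $M$, and $M_I$ for the submatrix with rows in $I$.

We regard $F:=\QQ(X)$ as a subfield of the field of formal Laurent series. We order it by declaring an element positive if its lowest nonzero coefficient is positive. Call a Laurent series \emph{tame} if its coefficient of $X^t$ is $O(C^t)$ for some $C$. The tame series form a ring that contains $F$.

We need one estimate. Let $R\in\ZZ[X]$ be positive, with lowest term of degree $d$. Let $L$ be an integer that is at least twice the sum of the absolute values of the coefficients of $R$. Then the coefficient of $X^t$ in $R/(1-LX)$ is $0$ for $t<d$, and for $t\ge d$ it is
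\begin{equation}\label{dominate}
\sum_{j=d}^{t}R_jL^{t-j}\ \ge\ L^{t-d}\Bigl(1-\frac1L\sum_{j>d}|R_j|\Bigr)\ \ge\ \frac12L^{t-d}.
\end{equation}

\smallskip
\noindent\textbf{Step 1: two groups of constraints.}
Let $J$ be the set of rows $i$ for which some $w\in F^n$ satisfies $Mw\le0$ and $M_iw<0$. Let $I$ be the set of the other rows. Adding up one witness for each row of $J$, we get a vector $w$ with
\[M_iw<0\quad(i\in J),\qquad M_iw=0\quad(i\in I).\]
For $i\in I$, Proposition~\ref{farkas} gives $\nu\ge0$ with $-M_i=\nu^TM$. Add the $i$-th unit vector to $\nu$, and sum the results over $i\in I$. This gives $\mu\in F^k$ with
\[\mu\ge0,\qquad\mu^TM=0,\qquad\mu_i>0\quad(i\in I).\]
After multiplying by a positive common denominator, $w$ and $\mu$ have entries in $\ZZ[X]$.

\smallskip
\noindent\textbf{Step 2: $M_Is$ is tame.}
The vector of slacks
\[\sigma:=\sum_{t\ge0}(b-A_0s_t-A_1s_{t+1})X^{t+1}\]
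has nonnegative coefficients. It satisfies $\sigma+Ms=\tau$, where $\tau:=A_1s_0+\frac{X}{1-X}b\in F^k$. Since $\mu^TM=0$, for every $L$ we have
\[\sum_{i=1}^k\frac{\mu_i}{1-LX}\,\sigma_i=\frac{\mu^T\tau}{1-LX}\in F.\]
For large $L$, every summand has nonnegative coefficients by~\eqref{dominate}. The sum is tame, so every summand is tame. For $i\in I$ we may divide by the nonzero element $\mu_i/(1-LX)$ of $F$, which shows that $\sigma_i$ is tame. Hence $M_is=\tau_i-\sigma_i$ is tame.

\smallskip
\noindent\textbf{Step 3: a tame vector $\hat s\in\ZZ[[X]]^n$ with $M_I\hat s=M_Is$.}
Choose $S\subseteq\{1,\dots,n\}$ such that the columns of $M_I$ outside $S$ form a basis of its column space over $F$. For each $j\in S$ there is a vector $w^j\in\ZZ[X]^n$ with $M_Iw^j=0$, whose $j$-th entry $\Delta_j$ is nonzero and whose other entries in $S$ are zero.

Let $aX^d$ be the lowest term of $\Delta_j$, and let $s^{(j)}$ be the $j$-th entry of $s$. By division with remainder, choose the coefficients of a series $q_j\in\ZZ[[X]]$ one after another so that the coefficients of $X^d,X^{d+1},\dots$ in $s^{(j)}-\Delta_jq_j$ lie in $\{0,\dots,|a|-1\}$. Put
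\[\hat s:=s-\sum_{j\in S}q_jw^j\in\ZZ[[X]]^n.\]
Then $M_I\hat s=M_Is$, and the entries of $\hat s$ in $S$ have bounded coefficients. The columns of $M_I$ outside $S$ form a matrix with a left inverse over $F$. So the remaining entries of $\hat s$ are $F$-linear combinations of the entries in $S$ and the entries of $M_Is$. By Step 2, they are tame.

\smallskip
\noindent\textbf{Step 4: repairing the rows in $J$.}
Choose $C$ such that the coefficients of $M\hat s$ are $O(C^t)$. For a large integer $L>C$, put
\[\tilde s=\sum_{t\ge0}\tilde s_tX^t:=\hat s+\frac{w}{1-LX}.\]
This vector is tame and has integer coefficients. Since $M_I\tilde s=M_Is$, every pair $(\tilde s_t,\tilde s_{t+1})$ satisfies the constraints in $I$. For $i\in J$, apply~\eqref{dominate} to the positive polynomial $-M_iw$. It shows that the coefficients of $M_i\tilde s$ tend to $-\infty$. So there is a $t_0$ such that all pairs $(\tilde s_t,\tilde s_{t+1})$ with $t\ge t_0$ also satisfy the constraints in $J$. The sequence $\tilde s_{t_0},\tilde s_{t_0+1},\dots$ is an infinite trace of at most exponential growth.
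\end{proof}

\section{Conclusion}\label{conclusion}

A single system of linear inequalities over the integers can simulate zero tests, and it can force its own initial state. As a result, termination of SLCs over $\ZZ$ is undecidable for eleven variables and $\Pi^0_2$-complete from fifteen variables on. The existence of a cycle is undecidable for ten variables, and a uniform bound on the length of shortest cycles exists only for one variable.

We have not found the smallest dimension in which termination is undecidable, and we do not claim that eleven is optimal. For one variable, decidability is known only under the Reachability Conjecture~\cite{Car26}. The cases of two to ten variables are open, and so is termination over $\QQ$.

\end{document}
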